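\documentclass[11pt,letterpaper]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumitem,hyperref}
\setenumerate{label=(\roman*)}

\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\dvol}{dV}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\card}{card}
\newcommand{\mA}{\mathcal{A}}
\newcommand{\mE}{\mathcal{E}}
\newcommand{\mG}{\mathcal{G}}
\newcommand{\mW}{\mathcal{W}}
\newcommand{\km}{\mathfrak{m}}
\newcommand{\bB}{\mathbb{B}}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\bS}{\mathbb{S}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\Lo}{\mathring{L}}
\newcommand{\ep}{\varepsilon}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\begin{document}

\title[Energy reduction and minimizers]{Energy reduction and minimizers for higher order Willmore energies}
\author{Claude}
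\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove a connected sum energy reduction for every M\"obius invariant curvature energy with nonzero leading term, in every even dimension $k\geq4$ and every codimension, with control of the regular homotopy class. For coercive energies and closed manifolds without nonseparating spheres, we then show that every regular homotopy class contains a smooth minimizer and that the reduction holds for the infima themselves.
\end{abstract}
\maketitle

\section{Introduction}

The Willmore energy of a closed surface $f:\Sigma^2\to\bR^n$ with averaged mean curvature vector $H$ is
\[
\mW(f)=\int_\Sigma|H|^2\dvol .
\]
It is M\"obius invariant, and its least value $4\pi$ is taken by round spheres. Let $\beta^n_p$ be its infimum in genus $p$. Simon \cite{Simon} showed that $\beta^n_p$ is attained provided that $\beta^n_p-4\pi$ is strictly subadditive in $p$. Following a proposal of Kusner \cite{Kusner}, Bauer and Kuwert \cite{BK} verified this condition: two closed surfaces, neither of them a round sphere, have a connected sum $f$ with $\mW(f)<\mW(f_1)+\mW(f_2)-4\pi$.

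The renormalized area expansion of Graham and Witten \cite{GW} gives an analogue $\mE_{GR}$ of $\mW$ in each even dimension, which was studied by Graham and Reichert \cite{GR}. In dimension four (see also \cite{Guven,Zhang}) it is the case $\mu=\nu=0$ of
\[
\mE^{(\mu,\nu)}(\Phi)=\int_\Sigma\Big(|\nabla H|^2-|H\cdot\Lo|^2+3|H|^4+\mu|\Lo|^4+\nu|\Lo^2|^2\Big)\dvol ,
\]
where $\Lo$ is the tracefree part of the second fundamental form $L$. Wu and Yan carried the inequality of Bauer and Kuwert over to this family.

\begin{theorem}[\cite{WY}]\label{WY}
Let $\mu,\nu\in\bR$, and let $\Phi_i:\Sigma_i^4\to\bR^n$, $i=1,2$, be closed immersed submanifolds, neither of them a round sphere. Then some immersion $\Phi$ of $\Sigma_1\#\Sigma_2$ satisfies
\[
\mE^{(\mu,\nu)}(\Phi)<\mE^{(\mu,\nu)}(\Phi_1)+\mE^{(\mu,\nu)}(\Phi_2)-8\pi^2 .
\]
\end{theorem}

They asked whether, for some $(\mu,\nu)$, the infimum of $\mE^{(\mu,\nu)}$ with prescribed Euler characteristic is always attained. Since then, Martino and Rivi\`ere \cite{MR} have developed a compactness theory for weak immersions in the relevant critical Sobolev space. Weak critical points were shown to be smooth by Bernard, Lan, Martino and Rivi\`ere \cite{BLMR} in dimension four, and by Lan \cite{Lan} in all even dimensions. For a related inequality for the Weyl energy, see \cite{MM}. To our knowledge, neither an energy reduction in dimension greater than four nor the existence of minimizers with prescribed topology in dimension at least four has been established. This paper addresses both.

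Throughout, $k=2m\geq4$ and $n>k$. Unless stated otherwise, immersions are smooth and their domains are closed connected $k$-manifolds. A \emph{curvature polynomial of weight $w$} is a linear combination of contractions of tensors $\nabla^{i_1}L\otimes\dots\otimes\nabla^{i_r}L$ with $\sum(i_s+1)=w$. A \emph{conformal energy} is a M\"obius invariant functional $\mE(\Phi)=\int_\Sigma F\dvol$, where $F$ is a scalar curvature polynomial of weight $k$. After integration by parts (Lemma \ref{normal}),
\begin{equation}\label{F}
F=a|\nabla^{m-1}L|^2+F',
\end{equation}
where each term of $F'$ has at least four factors, each with at most $m-2$ derivatives. We call $a$ the \emph{leading coefficient}. It equals $\frac1{16}$ for $\mE^{(\mu,\nu)}$, and it is nonzero for $\mE_{GR}$ in every even dimension; see \cite[Section 5]{GR} and \cite[Section 1.3]{Lan}.

By invariance, $\mE$ extends to immersions into $\bS^n=\bR^n\cup\{\infty\}$. The \emph{class} $[\Phi]$ consists of the immersions which, after reparametrization by a diffeomorphism, are regularly homotopic to $\Phi$ in $\bS^n$. Two classes have finitely many \emph{connected sums}, defined in Section \ref{sum}. For oriented domains, both $\Sigma_1\#\Sigma_2$ and $\Sigma_1\#\overline{\Sigma}_2$ occur among them. We write $\mE_0$ for the energy of a round sphere and, for a class $\sigma$,
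\[
\mE(\sigma):=\inf_{\Phi\in\sigma}\mE(\Phi),\qquad e:=\mE-\mE_0 .
\]

\begin{theorem}\label{Main1}
Let $\mE$ be a conformal energy with $a\neq0$, and let $\Phi_i:\Sigma_i^k\to\bR^n$, $i=1,2$, be immersions, neither of them a round sphere. Then every connected sum of $[\Phi_1]$ and $[\Phi_2]$ contains an immersion $\Phi$ into $\bR^n$ with
\[
\mE(\Phi)<\mE(\Phi_1)+\mE(\Phi_2)-\mE_0 .
\]
If $\Phi_1$ and $\Phi_2$ are embeddings, then $\Phi$ can be taken to be an embedding.
\end{theorem}

In Theorems \ref{WY} and \ref{Main1} the energy saved depends on $\Phi_1$ and $\Phi_2$. The next result bounds it below in terms of their classes. We call $\mE$ \emph{coercive} if $a>0$ and $\mE\geq c\int|L|^k\dvol$ for some $c>0$. Examples are $\mE^{(\mu,\nu)}$ with $\mu>\frac1{12}$ and $\nu\geq0$, and Lemma \ref{coercive} gives examples in every even dimension. We call $\Sigma$, and any class of immersions of $\Sigma$, \emph{admissible} if every embedded $(k-1)$-sphere separates $\Sigma$. This holds whenever $\pi_1(\Sigma)$ has no free factor $\bZ$, in particular for simply connected manifolds and for tori.

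\begin{theorem}\label{Main2}
Let $\mE$ be a coercive conformal energy.
\begin{enumerate}
\item Every admissible class contains a smooth immersion which minimizes $\mE$ in that class.
\item For each $\Lambda$, only finitely many admissible classes have $\mE(\sigma)\leq\Lambda$.
\item If $\sigma_1,\sigma_2$ are admissible and neither contains a round sphere, then each of their connected sums $\sigma$ satisfies
\[
\mE(\sigma)<\mE(\sigma_1)+\mE(\sigma_2)-\mE_0 .
\]
\end{enumerate}
\end{theorem}

By (i) and (ii), $\mE$ attains its infimum on every nonempty union of admissible classes. One may take all immersions of a given admissible manifold, or all immersions of simply connected manifolds with given Euler characteristic. So the simply connected version of the question of Wu and Yan has a positive answer. For the question as they posed it, let $\gamma_\chi$ be the infimum of $\mE$ over all immersions of all manifolds with Euler characteristic $\chi$.

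\begin{theorem}\label{Main3}
Let $\mE$ be a coercive conformal energy. If $\gamma_\chi+\mE_0<\gamma_{\chi+2}$, then $\gamma_\chi$ is attained by a smooth immersion. For the energy $\mE+\mu\int|\Lo|^k\dvol$ with $\mu$ sufficiently large, this condition holds for a set of positive integers $\chi$ of positive lower density.
\end{theorem}

We do not settle the question for every $\chi$. The obstacle is the pinching of a nonseparating sphere, as may happen for $\bS^1\times\bS^{k-1}$, which a connected sum inequality does not exclude.

Let us describe the proofs. Theorem \ref{Main1} follows the plan of \cite{Kusner,BK,WY}: one summand is inverted, shrunk and attached to the other, and the gain comes from the interaction of the two tracefree second fundamental forms. Those papers solve a polyharmonic boundary value problem on the neck. We simply add the two graph functions after cutting them off at well separated scales. The interaction is then a single boundary integral, and no formula for $\mE$ is needed. Control of the class is special to higher dimensions: for surfaces in $\bR^4$ the orientations in the construction cannot always be prescribed \cite{BHM}.

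Theorems \ref{Main2} and \ref{Main3} are proved by concentration--compactness in the sense of Lions \cite{Lions}. If a minimizing sequence splits, we cut it along a good slice, adapting Simon's method \cite{Simon}. Theorem \ref{Main1} and an induction on the energy then give a contradiction. There is no branching, since $\bS^{k-1}$ is simply connected. If the sequence does not split, we run the gradient flow for a fixed time and obtain a smoothly convergent minimizing sequence. The model for this step is the lifespan theorem of Kuwert and Schätzle \cite{KS}. Weak immersions are not used.

Section \ref{prelim} collects background material. Sections \ref{inversion}--\ref{estimate} construct the connected sum and compute its energy. Sections \ref{necks} and \ref{flow} treat the cutting and the flow, and Section \ref{conclusion} completes the proofs.

\section{Preliminaries}\label{prelim}

\subsection{Submanifold geometry}
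We write $H=\frac1k\tr L$ and $\Lo=L-Hg$, and we use $\nabla$ for the induced connections on the tangent and normal bundles. The volume element is often omitted. We identify $\bR^k$ with $\bR^k\times\{0\}\subset\bR^n$, put $I(X)=X/|X|^2$, and fix a smooth $\zeta:[0,\infty)\to[0,1]$ which equals $1$ near $[0,1]$ and $0$ near $[2,\infty)$. The measure
\[
\km_\Phi:=\Phi_*\big(|\Lo|^k\dvol\big)
\]
satisfies $\km_{T\circ\Phi}=T_*\km_\Phi$ for every M\"obius transformation $T$. The orientation preserving M\"obius transformations form a connected group, so they preserve classes. Set
\[
\rho_N:=\sum_{i=0}^{N-1}|\nabla^iL|^{\frac{2N+2}{i+1}},\qquad \rho:=|\nabla^{m-1}L|^2+\rho_{m-1}.
\]

\begin{lemma}\label{normal}
Let $F$ be a scalar curvature polynomial of weight $2N+2$, $N\geq1$. Modulo a divergence, $F=c|\nabla^NL|^2+F'$, where each term of $F'$ has at least four factors, each with at most $N-1$ derivatives. In particular $|F'|\leq C\rho_N$. Only the terms of $F$ with two factors contribute to $c$.
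\end{lemma}

\begin{proof}
Normal indices are contracted in pairs, so the number of factors is even. A term with at least four factors has at most $2N-2$ derivatives. If one factor has more than $N-1$ of them, integrate by parts until it has exactly $N-1$.

By the equations of Gauss, Codazzi and Ricci, $\nabla^iL$ is symmetric in its tangential indices modulo terms with three factors. In a term with two factors we may arrange that both are $\nabla^NL$. If one factor contains a trace, so does the other, and modulo terms with four factors the term is $\langle\nabla^\alpha A_\alpha,\nabla^\beta B_\beta\rangle$ with $A,B$ contractions of $\nabla^{N-1}L$. Two integrations by parts and a commutation replace it by $\langle\nabla^\beta A_\alpha,\nabla^\alpha B_\beta\rangle$, which has fewer traces. Repeating this gives $|\nabla^NL|^2$. The bound on $F'$ is Young's inequality.
\end{proof}

From now on the density of a conformal energy is taken in the form \eqref{F}. Thus $|F|\leq C\rho$.

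\subsection{Interpolation and coercivity}
Hamilton's inequalities \cite[Section 12]{Hamilton} state that, for a tensor $T$, $2\leq p\leq\infty$ and $0\leq i\leq N$,
\begin{equation}\label{Ham}
\|\nabla^iT\|_{q}\leq C\|T\|_p^{1-\frac iN}\|\nabla^NT\|_2^{\frac iN},\qquad \frac1q=\frac{N-i}{Np}+\frac{i}{2N},
\end{equation}
with $C$ independent of the immersion. Their proof is an integration by parts and applies to tensors with values in the normal bundle. Taking $p=2N+2$ gives, for each $\eta>0$,
\begin{equation}\label{interp}
\sum_{i=0}^{N-1}\int|\nabla^iT|^{\frac{2N+2}{i+1}}\leq\eta\int|\nabla^NT|^2+C_\eta\int|T|^{2N+2}.
\end{equation}
By \eqref{F} and \eqref{interp} with $N=m-1$, a coercive energy satisfies
\begin{equation}\label{rhobound}
\int_\Sigma\rho\leq C\mE(\Phi).
\end{equation}

\begin{lemma}\label{coercive}
Let $\mE$ be a conformal energy with $a>0$, and let $\mE_0+2\lambda>0$. Then $\mE+\lambda\chi(\Sigma)+\mu\int|\Lo|^k$ is a coercive conformal energy for all large $\mu$.
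\end{lemma}

\begin{proof}
By the Gauss--Bonnet--Chern formula and the Gauss equation, $\chi$ is a conformal energy with leading coefficient zero. So we may assume $\lambda=0$ and $\mE_0>0$. Substitute $L=\Lo+Hg$ in $F'$, and eliminate derivatives of $H$ using $(k-1)\nabla H=\dv\Lo$. The terms containing only $H$ add up to $b|H|^k$, where $b\Vol(\bS^k)=\mE_0>0$. Hence
\[
F'\geq\frac b2|H|^k-C\sum_{i=0}^{m-2}|\nabla^i\Lo|^{\frac k{i+1}}.
\]
Now apply \eqref{interp} with $T=\Lo$ and $N=m-1$.
\end{proof}

Since $\chi$ is constant on a class, Theorem \ref{Main2}(i) therefore applies to $\pm\mE_{GR}+\mu\int|\Lo|^k$ for large $\mu$, with the sign chosen so that $a>0$.

\subsection{Monotonicity and compactness}
Let $\Sigma(y,r):=\Phi^{-1}(\bB_r(y))$. For smooth $f\geq0$, the divergence theorem for $f\,(\Phi-y)$ gives
\[
\frac{d}{dt}\Big(t^{-k}\int_{\Sigma(y,t)}f\Big)\geq-t^{-k}\int_{\Sigma(y,t)}\big(|\nabla f|+k|H|f\big)
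\]
in the sense of distributions. With $y=\Phi(p)$ we get the mean value inequality
\begin{equation}\label{mean}
\Vol(\bB^k_1)f(p)\leq s^{-k}\int_{\Sigma(y,s)}f+\int_0^st^{-k}\int_{\Sigma(y,t)}\big(|\nabla f|+k|H|f\big)\,dt .
\end{equation}
For surfaces, the following facts are found in \cite{Simon} and \cite{KS2}.

\begin{lemma}\label{mono}
Let $\Phi:\Sigma\to\bR^n$ satisfy $\int\rho\leq\Lambda$.
\begin{enumerate}
\item $\Vol\Sigma(y,r)\leq C\Lambda r^k$ for all $y,r$, and $\int|\Phi^\perp|^2|\Phi|^{-k-2}\leq C\Lambda$.
\item $\Phi(\Sigma)$ misses a ball of radius $r_0(\Lambda)>0$ contained in $\bB_1(0)$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) We may take $y=0$. Let $R=(r^2+|\Phi|^2)^{1/2}$. Then $\dv_\Sigma(R^{-s}\Phi)\geq(k-s)R^{-s}$ for $s\geq0$. For a tensor $T$ and $2\leq s\leq k-2$, the divergence theorem gives
\[
(k-s)\int|T|^2R^{-s}\leq\int\big(2|T||\nabla T|+k|H||T|^2\big)R^{1-s},
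\]
and so $\int|T|^2R^{-s}\leq C\int(|\nabla T|^2+|H\otimes T|^2)R^{2-s}$. Applying this $m-1$ times yields $\int|H|^2R^{2-k}\leq C\int\rho$. Next, $\dv_\Sigma(R^{-k}\Phi)=k(r^2+|\Phi^\perp|^2)R^{-k-2}$, so
\[
\int\frac{r^2+|\Phi^\perp|^2}{R^{k+2}}=-\int\frac{H\cdot\Phi^\perp}{R^k}\leq\frac12\int\frac{|\Phi^\perp|^2}{R^{k+2}}+\frac12\int\frac{|H|^2}{R^{k-2}}.
\]
This gives the volume bound and, as $r\to0$, the second bound.

(ii) Let $y\in\Phi(\Sigma)$ and $V(t)=\Vol\Sigma(y,t)$. The Michael--Simon inequality \cite{MS} gives $V^{1-1/k}\leq CV'+C\|H\|_{L^k(\Sigma(y,r))}V^{1-1/k}$ for almost every $t<r$. Consequently
\[
r^{-k}\Vol\Sigma(y,r)+\int_{\Sigma(y,r)}|H|^k\geq c>0 .
\]
Place at least $cr^{-n}$ disjoint balls of radius $2r$ in $\bB_1(0)$. If all the concentric balls of radius $r$ meet $\Phi(\Sigma)$, summation and (i) give $r^{-n}\leq C\Lambda(r^{-k}+1)$. This fails for small $r$.
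\end{proof}

We also use Breuning's extension of Langer's compactness theorem.

\begin{theorem}[{\cite[Theorems 1.1 and 1.3]{Breuning}}]\label{compact}
Consider a sequence of immersions of closed connected $d$-manifolds into $\bR^n$, with bounded volumes and with images meeting a fixed ball. If the second fundamental forms are bounded in $L^p$ for some $p>d$, then a subsequence converges in $C^1$, after reparametrization, to an immersion of a closed manifold. If $\|\nabla^iL\|_\infty$ is bounded for each $i\geq0$, the convergence can be taken to be smooth.
\end{theorem}

\section{Energy identity under inversion}\label{inversion}

The following identity was proved for $\mW$ in \cite{BK}, and for $\mE^{(\mu,\nu)}$ in \cite{WY} by means of the extrinsic Paneitz operator. It is in fact a consequence of invariance alone.

\begin{proposition}\label{identity}
Let $\mE$ be a conformal energy and $\Phi:\Sigma\to\bS^n$ an immersion. Then $F$ is integrable on $\Sigma\setminus\Phi^{-1}(\infty)$, and
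\begin{equation}\label{loss}
\int_{\Sigma\setminus\Phi^{-1}(\infty)}F\dvol=\mE(\Phi)-\mE_0\card\Phi^{-1}(\infty).
\end{equation}
\end{proposition}

\begin{proof}
Suppose first that each end is exactly $\Pi_i\setminus D_i$, with $D_i$ a disc in a $k$-plane $\Pi_i$. Let $K$ be the compact remainder of $\Sigma$. Take a M\"obius transformation $T$ such that $T^{-1}(\infty)$ is a finite point lying neither on $\Phi(\Sigma)$ nor on any $\Pi_i$. As $T(\Pi_i\cup\{\infty\})$ is a round sphere,
\[
\mE(\Phi)=\int_K(F\dvol)_{T\circ\Phi}+\sum_i\Big(\mE_0-\int_{D_i}(F\dvol)_T\Big).
\]
Letting $T$ tend to the identity proves \eqref{loss} in this case.

In general, translate so that $0\notin\Phi(\Sigma)$. Near each preimage of $0$, the immersion $I\circ\Phi$ is the graph over its tangent plane of a function $u=O(|x|^2)$. Replace $u$ by $u_s=(1-\zeta(|x|/s))u$. After inversion this gives an immersion with planar ends. Both $u$ and $u_s$ have $j$-th derivatives bounded by $C_j|x|^{2-j}$. So the part of either graph over $\{t/2\leq|x|\leq t\}$, dilated by $1/t$, is $O(t)$-close in $C^{m+1}$ to a flat annulus centered at $0$. The same is then true of its image under $I$. Since $F$ is at least quadratic and $|F|\dvol$ is scale invariant, each such piece has $\int|F|=O(t^2)$. Summing over dyadic $t\leq2s$ shows that $F$ is integrable, and that the replacement changes each side of \eqref{loss} by $O(s^2)$. Let $s\to0$.
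\end{proof}

\section{Expansion at infinity}\label{expansion}

On the graph of an $\bR^{n-4+4-k}$-valued function $w$, that is, a function with values in the orthogonal complement $\bR^{n-k}$ of $\bR^k$, write $F\dvol=f[w]\,dx$.

\begin{lemma}\label{graph}
If $\theta\leq1$ and $|D^jw(x)|\leq\theta|x|^{1-j}$ for $1\leq j\leq m+1$, then at $x$
\[
\big|f[w]-a|D^{m+1}w|^2\big|\leq C\theta^4|x|^{-k},\qquad |f[w]|\leq C\theta^2|x|^{-k}.
\]
\end{lemma}

\begin{proof}
By scaling, assume $|x|=1$. The density $f[w]$ is a smooth function of $(Dw,\dots,D^{m+1}w)$. It is even, because reflection in $\bR^k$ is an isometry. Since $\nabla^iL=D^{i+2}w$ to first order, its quadratic Taylor polynomial is $a|D^{m+1}w|^2$.
\end{proof}

We say that $(\Phi,p)$ is \emph{normalized at $0$} if $\Phi(p)=0$ and $d\Phi(T_p\Sigma)=\bR^k$. It is \emph{normalized at $\infty$} if $(I\circ\Phi,p)$ is normalized at $0$.

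\begin{lemma}\label{end}
Let $(\Phi,p)$ be normalized at $\infty$, let $I\circ\Phi$ be the graph of $u$ near $p$, and put $h(x)=\frac12D^2u(0)(x,x)$. Then a punctured neighborhood of $p$ is the graph of a function $\hat u$ over the exterior of a ball, and
\[
\big|D^j\big(\hat u(y)-|y|^{-2}h(y)\big)\big|\leq C_j|y|^{-1-j}\qquad\text{for all }j\geq0 .
\]
\end{lemma}

\begin{proof}
Write $u(t\omega)=t^2b(t,\omega)$ with $b$ smooth on $[0,t_0)\times\bS^{k-1}$ and $b(0,\omega)=h(\omega)$. Then
\[
I(t\omega,u(t\omega))=\Big(\frac\omega s,\frac{b}{1+t^2|b|^2}\Big),\qquad s=t(1+t^2|b|^2).
\]
The pair $(s,\omega)$ is a smooth coordinate system near $t=0$. So $\hat u$ is a smooth function of $(1/|y|,y/|y|)$ up to $1/|y|=0$, where it equals $h(\omega)$.
\end{proof}

\section{Construction of the connected sum}\label{sum}

Let $(\Phi_1,p_1)$ be normalized at $\infty$ and $(\Phi_2,p_2)$ at $0$. Let $u_1$ and $u_2$ be the graph functions of $I\circ\Phi_1$ and $\Phi_2$ at these points, and put
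\[
P_i=D^2u_i(0),\qquad h_i(x)=\tfrac12P_i(x,x).
\]
For small $\ep>0$, the end of $\ep^3\Phi_1$ at $p_1$ is the graph of $U(x)=\ep^3\hat u_1(\ep^{-3}x)$. Remove from $\ep^3\Phi_1$ the point $p_1$ and the part of this graph over $\{|x|>\ep^2\}$. Remove from $\Phi_2$ the graph of $u_2$ over $\{|x|<2\ep\}$. Join the remaining pieces by the graph over $A=\{\ep^2\leq|x|\leq2\ep\}$ of
\[
w=v+z,\qquad v=\zeta(|x|/\ep)\,U,\qquad z=\big(1-\zeta(|x|/\ep^2)\big)u_2 .
\]
The result is a smooth immersion $\Phi_\ep:\Sigma_1\#\Sigma_2\to\bS^n$. If $\Phi_1$ and $\Phi_2$ are embeddings, the three pieces have disjoint interiors for small $\ep$, and $\Phi_\ep$ is an embedding.

The construction depends smoothly on $\ep$ and on the data. Hence $[\Phi_\ep]$ is independent of small $\ep$, and it does not change along smooth paths of normalized pairs. Any class obtained in this way from $\Phi_1\in\sigma_1$ and $\Phi_2\in\sigma_2$ is called a \emph{connected sum} of $\sigma_1$ and $\sigma_2$.

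\begin{lemma}\label{classes}
Two classes $\sigma_1,\sigma_2$ have at most four connected sums. Given any $\Psi_i\in\sigma_i$ and any points $q_i$ of their domains, each connected sum is obtained from pairs $(T_i\circ\Psi_i,q_i)$, with $T_i$ orientation preserving M\"obius transformations, for which $P_1$ and $P_2$ are tracefree.
\end{lemma}

\begin{proof}
Let a connected sum be obtained from $(\Phi_i,p_i)$. After reparametrization, join $\Phi_i$ to $\Psi_i$ by a regular homotopy and $p_i$ to $q_i$ by a path. The group $SO(n+1)$ acts transitively on the $k$-planes tangent to $\bS^n$. By path lifting, we can compose the homotopy with rotations, starting at the identity, so that the pairs stay normalized. So the sum is obtained from rotated copies of $(\Psi_i,q_i)$. The rotations normalizing $(\Psi_i,q_i)$ form a coset of $S(O(k)\times O(n-k))$, which has two components. This proves the first claim.

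Translation by $b\in\bR^{n-k}$ preserves normalization at $\infty$ and adds $b$ to $\hat u_1$. By Lemma \ref{end} it adds $b|x|^2$ to $h_1$. So a path of translations makes $P_1$ tracefree. Their conjugates by $I$ do the same for $P_2$.
\end{proof}

The two components in this proof induce opposite orientations on $\bR^k$. This is why both $\Sigma_1\#\Sigma_2$ and $\Sigma_1\#\overline\Sigma_2$ occur.

\section{Energy estimate}\label{estimate}

\begin{proposition}\label{asymptotics}
If $P_1$ and $P_2$ are tracefree, then for every conformal energy
\[
e(\Phi_\ep)=e(\Phi_1)+e(\Phi_2)-(4\pi)^m\,m!\;a\,\langle P_1,P_2\rangle\,\ep^3+O(\ep^4).
\]
\end{proposition}

For $k=4$ and $a=\frac1{16}$ the constant is $2\pi^2$, in agreement with the interaction term in \cite[Section 7]{WY}.

\begin{proof}
The gluing removes exactly one preimage of $\infty$. By Proposition \ref{identity},
\[
e(\Phi_\ep)-e(\Phi_1)-e(\Phi_2)=\int_Af[v+z]-\int_{|x|>\ep^2}f[U]-\int_{|x|<2\ep}f[u_2].
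\]
On the relevant domains,
\[
|D^jU|+|D^jv|\leq C\ep^3|x|^{-j},\qquad |D^ju_2|+|D^jz|\leq C|x|^{2-j}.
\]
We have $v=U$ for $|x|\leq\ep$ and $z=u_2$ for $|x|\geq2\ep^2$. By Lemma \ref{graph}, the last two integrals above differ from $\int_Af[v]$ and $\int_Af[z]$ by at most
\[
C\int_{|x|>\ep}\ep^6|x|^{-2-k}\,dx+C\int_{|x|<2\ep^2}|x|^{2-k}\,dx=O(\ep^4).
\]
Apply Lemma \ref{graph} to $v$, $z$ and $v+z$ with $\theta=C(\ep^3/|x|+|x|)$. Since $\int_A\theta^4|x|^{-k}dx=O(\ep^4)$,
\begin{equation}\label{cross}
e(\Phi_\ep)-e(\Phi_1)-e(\Phi_2)=2a\int_A\langle D^{m+1}v,D^{m+1}z\rangle+O(\ep^4).
\end{equation}
Put $v_0=\zeta(|x|/\ep)|x|^{-2}h_1$ and $z_0=(1-\zeta(|x|/\ep^2))h_2$. By Lemma \ref{end} and Taylor's formula,
\[
|D^j(v-\ep^3v_0)|\leq C\ep^6|x|^{-1-j},\qquad |D^j(z-z_0)|\leq C|x|^{3-j}.
\]
So replacing $(v,z)$ by $(\ep^3v_0,z_0)$ in \eqref{cross} causes an error of at most $C\int_A(\ep^6|x|^{-1}+\ep^3|x|)|x|^{-k}dx=O(\ep^4)$.

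The polynomials $h_i$ are harmonic, and $\Delta(|x|^sh_1)=s(s+k+2)|x|^{s-2}h_1$. Hence $G:=(-\Delta)^mv_0$ satisfies
\[
G=4^m(m!)^2|x|^{-k-2}h_1,\qquad \Delta G=0\qquad\text{for }0<|x|\leq\ep .
\]
As $z_0$ vanishes near the inner boundary of $A$ and $v_0$ near the outer one, we may integrate by parts. Since $z_0=h_2$ for $|x|\geq\ep$, Green's formula gives
\begin{align*}
\int_A\langle D^{m+1}v_0,D^{m+1}z_0\rangle&=-\int_{|x|>\ep}\Delta G\cdot h_2=\int_{|x|=\ep}\big(h_2\cdot\partial_rG-G\cdot\partial_rh_2\big)\\
&=-(k+2)4^m(m!)^2\int_{\bS^{k-1}}h_1\cdot h_2 .
\end{align*}
Finally, $\int_{\bS^{k-1}}h_1\cdot h_2=\frac{\Vol(\bS^{k-1})}{2k(k+2)}\langle P_1,P_2\rangle$ and $\Vol(\bS^{k-1})=k\pi^m/m!$.
\end{proof}

\begin{lemma}\label{weak}
Let $\mE$ be a conformal energy.
\begin{enumerate}
\item Every connected sum $\sigma$ of $[\Phi_1]$ and $[\Phi_2]$ has $e(\sigma)\leq e(\Phi_1)+e(\Phi_2)$.
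\item If $\mE$ is bounded below on the set of all immersions, then $e\geq0$.
\item If $\mE$ is coercive, then $e\geq c\int|\Lo|^k$.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (i) follows from Lemma \ref{classes} and Proposition \ref{asymptotics}. If $e(\Phi)<0$, then by (i) the sums of many copies of $\Phi$ have arbitrarily negative energy. This proves (ii). For (iii), apply (ii) to the nonnegative conformal energy $\mE-c\int|\Lo|^k$.
\end{proof}

\section{Cutting along necks}\label{necks}

This section reverses the construction of Section \ref{sum}. A bound on $\int\rho$ does not control the tangent planes pointwise on an annulus. We therefore work on a single slice, where the bound is subcritical.

\begin{lemma}\label{slice}
Let $\Phi_j:\Sigma_j\to\bR^n$ satisfy $\int_{\Sigma_j}\rho\leq\Lambda$, and let $0<s_j<t_j$ with $t_j/s_j\to\infty$. For large $j$ there are regular values $r_j\in(s_j,t_j)$ of $|\Phi_j|$ with the following properties, stated after the dilation which makes $r_j=1$.
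\begin{enumerate}
\item On $Z_j=\{|\Phi_j|=1\}$ we have $\sup|\Phi_j^\perp|\to0$ and $\int_{Z_j}\rho\to0$.
\item If $S_j$ is a component of $Z_j$, then a subsequence of $\Phi_j|_{S_j}$ converges in $C^1$, after reparametrization, to a diffeomorphism onto an equatorial $(k-1)$-sphere of $\bS^{n-1}$.
\item The number of components of $Z_j$ is bounded.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\ell_j=\log(t_j/s_j)$ and $\delta_j=\ell_j^{-1/2}$. By Lemma \ref{mono}, the measures $\omega_j=(\rho+|\Phi_j^\perp|^2|\Phi_j|^{-k-2})\dvol$ have bounded mass. Apply the Hardy--Littlewood maximal inequality to their images under $\log|\Phi_j|$. For $\log r$ outside a set of measure $C\ell_j^{1/2}$, we get
\begin{equation}\label{maximal}
\omega_j\big(\big\{\big|\log|\Phi_j|-\log r\big|<t\big\}\big)\leq\delta_jt\qquad\text{for all }t>0 .
\end{equation}
By the coarea formula and Lemma \ref{mono},
\[
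\int_{s_j}^{t_j}r^{1-k}\mathcal H^{k-1}(\{|\Phi_j|=r\})\frac{dr}r\leq\int_{\{s_j<|\Phi_j|<t_j\}}|\Phi_j|^{-k}\leq C\ell_j .
\]
So we can choose $r_j\in(s_j,t_j)$ satisfying \eqref{maximal} such that, after dilation, $\mathcal H^{k-1}(Z_j)\leq C$.

Let $p\in Z_j$, $y=\Phi_j(p)$ and $t\leq\frac12$. By \eqref{maximal}, $\omega_j(\Sigma_j(y,t))\leq C\delta_jt$. H\"older's inequality and the volume bound then give $\int_{\Sigma_j(y,t)}|L|\leq C(\delta_jt)^{1/k}t^{k-1}$. Since $\nabla_X\Phi_j^\perp=-L(X,\Phi_j^\top)$, the function $f=|\Phi_j^\perp|^2$ satisfies $|\nabla f|+k|H|f\leq C|L|$ on $\Sigma_j(y,\frac12)$. Hence \eqref{mean} gives
\[
|\Phi_j^\perp(p)|^2\leq C\delta_j+C\delta_j^{1/k}\int_0^{1/2}t^{\frac1k-1}dt\longrightarrow0 .
\]
In particular $1$ is a regular value. Letting $t\to0$ in \eqref{maximal} gives $\int_{Z_j}\rho\leq C\delta_j$. This proves (i).

The second fundamental form of $Z_j$ in $\bS^{n-1}$ is the restriction to $TZ_j$ of
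\[
B=L+g\,\Phi_j-(g+\Phi_j\cdot L)\frac{\Phi_j^\top}{|\Phi_j^\top|^2}.
\]
Thus $|B|\leq C(|L|+|\Phi_j^\perp|)$, which tends to zero in $L^k(Z_j)$. As $k>\dim Z_j$, Theorem \ref{compact} applies to $\Phi_j|_{S_j}$. The $k$-plane $d\Phi_j(TS_j)\oplus\bR\Phi_j$ has gradient bounded by $C|B|$, so it is constant in the limit. The limit is therefore a covering of an equatorial $(k-1)$-sphere. That sphere is simply connected, which gives (ii). By (ii), for large $j$ every component has volume at least $\frac12\Vol(\bS^{k-1})$, and (iii) follows.
\end{proof}

\begin{proposition}\label{cut}
Let $\mE$ be a conformal energy, and let $S_j$ be components converging as in Lemma \ref{slice}(ii).
\begin{enumerate}
\item Suppose that $S_j$ separates $\Sigma_j$ into parts $\Sigma_j^-$ and $\Sigma_j^+$. Up to a similarity, $\Phi_j|_{\Sigma_j^\pm}$ extends to an immersion $\Phi_j^\pm$ into $\bS^n$ of the manifold obtained by closing $\Sigma_j^\pm$ with a disc, in such a way that
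\[
e(\Phi_j^-)+e(\Phi_j^+)=e(\Phi_j)+o(1)
\]
and, with suitable labelling, $[\Phi_j]$ is a connected sum of $[\Phi_j^-]$ and $[\Phi_j^+]$.
\item Suppose that $S_j$ does not separate. Then a connected manifold with Euler characteristic $\chi(\Sigma_j)+2$ has an immersion with energy $\mE(\Phi_j)+\mE_0+o(1)$.
\end{enumerate}
\end{proposition}

\begin{proof}
Dilate and rotate so that $r_j=1$ and the limit sphere is $\bS^{k-1}\subset\bR^k$. For $x\in\bR^k$ and $y\in\bR^{n-k}$ with $|y|<|x|$, put
\[
\Theta(x,y)=\big(\sqrt{1-|y|^2/|x|^2}\;x,\;y\big).
\]
This is a diffeomorphism onto its image, $|\Theta(x,y)|=|x|$, and $\Theta$ agrees with the identity to first order along $\{y=0\}$. Call $x\mapsto\Theta(x,u(x))$ the $\Theta$-graph of $u$. By Lemma \ref{slice}, a neighborhood of $S_j$ is the $\Theta$-graph of a smooth function $u_j$ defined near $\bS^{k-1}$, and $|u_j|+|Du_j|\to0$ uniformly on $\bS^{k-1}$. The neighborhood may depend on $j$.

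\emph{Step 1: estimates on the slice.} For a $\Theta$-graph with $\frac12\leq|x|\leq2$ and $|u|+|Du|$ small, induction on $i$ gives
\begin{equation}\label{Theta}
\nabla^iL=K\,D^{i+2}u+\sum K_{l_1\dots l_r}\big(D^{l_1}u,\dots,D^{l_r}u\big)+O(|u|+|Du|).
\end{equation}
Here the coefficients are smooth functions of $(x,u,Du)$, the map $K$ is uniformly injective, and the sum runs over $r\geq1$, $2\leq l_s\leq i+1$ and $\sum(l_s-1)\leq i+1$. The last term has the stated size because $u=0$ describes a plane. By Lemma \ref{slice}(i), H\"older's inequality and induction, $D^{i+2}u_j\to0$ in $L^{k/(i+1)}(\bS^{k-1})$ for $0\leq i\leq m-1$. In particular,
\[
\partial_r^iu_j\to0\quad\text{in }H^{m+1-i}(\bS^{k-1}),\qquad 0\leq i\leq m .
\]

\emph{Step 2: extension.} The trace map $H^{m+3/2}(\bR^k)\to\prod_{i=0}^mH^{m+1-i}(\bS^{k-1})$ has a bounded right inverse which preserves smoothness. So there are smooth $v_j$, supported in $\{\frac12<|x|<2\}$, which agree with $u_j$ to order $m$ along $\bS^{k-1}$ and tend to zero in $H^{m+3/2}\subset C^1\cap H^{m+1}$. For fixed $j$, the function $\zeta(||x|-1|/t)(u_j-v_j)$ tends to zero in $C^1\cap H^{m+1}$ as $t\to0$. Adding it to $v_j$ for small $t$, we obtain smooth functions $\tilde u_j$, supported in the same annulus, with
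\[
\tilde u_j=u_j\ \text{ near }\bS^{k-1},\qquad \tilde u_j\to0\ \text{ in }C^1\cap H^{m+1}.
\]
Since $H^{m+1}\subset W^{i+2,k/(i+1)}$, formula \eqref{Theta} shows that $\int|F|\leq C\int\rho\to0$ on the $\Theta$-graph of $\tilde u_j$.

\emph{Step 3: the energy.} Cut $\Sigma_j$ along $S_j$. To the side on which $|\Phi_j|>1$ near $S_j$, attach the $\Theta$-graph of $\tilde u_j$ over $\{|x|\leq1\}$. To the other side, attach the $\Theta$-graph over $\{|x|\geq1\}$ together with $\infty$. The result is smoothly immersed in $\bS^n$. We have added $o(1)$ to $\int F$ and one preimage of $\infty$. By Proposition \ref{identity}, the total energy is $\mE(\Phi_j)+\mE_0+o(1)$. The Euler characteristic has increased by $2$. This proves (ii) and the energy formula in (i).

\emph{Step 4: the class.} In case (i), let $\Phi_j^-$ be the piece containing the exterior disc. It is normalized at $\infty$, and $\Phi_j^+$ is normalized at $0$, at the centers of the added discs. Let $\psi$ be a cutoff function supported in a thin neighborhood of $\bS^{k-1}$ and equal to $1$ near $\bS^{k-1}$. For $0\leq t\leq1$, replace $u_j$ by $(1-t\psi)u_j$ on $\Sigma_j$, and $\tilde u_j$ by $(1-t)\tilde u_j$ on the discs. This deforms $\Phi_j$ and the two normalized pairs simultaneously. At $t=1$ the discs are flat and $\Phi_j$ is flat near $S_j$. The connected sum then consists of $\lambda\Phi_j|_{\Sigma_j^-}$, the flat annulus $\{\lambda\leq|x|\leq1\}$ and $\Phi_j|_{\Sigma_j^+}$, with $\lambda=\ep^3$. Increasing $\lambda$ to $1$ gives a regular homotopy to $\Phi_j$.
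\end{proof}

\section{Regularization by the gradient flow}\label{flow}

\begin{lemma}\label{sup}
For every $\eta>0$ there is $\delta>0$ with the following property. Let $0<r\leq1$, and let $\Phi:\Sigma\to\bR^n$ satisfy $\Vol\Sigma\geq\frac12$ and $\km_\Phi(\bB_r(y))\leq\delta$ for all $y$. Then
\[
\|L\|_\infty^{k+2}\leq\eta\|\nabla^kL\|_2^2+(\delta r)^{-k-2}.
\]
\end{lemma}

\begin{proof}
Otherwise take counterexamples with $\delta=1/j$ and dilate each by the factor $\|L\|_\infty$. We obtain immersions $\Phi_j$ and points $p_j$ with
\[
\|L\|_\infty=|L(p_j)|=1,\quad \|\nabla^kL\|_2^2\leq\eta^{-1},\quad \sup_y\km_{\Phi_j}(\bB_j(y))\leq\frac1j,\quad \Vol\Sigma_j\geq\frac{j^k}2 .
\]
By \eqref{Ham}, $\|\nabla L\|_{2k}\leq C$. Since $|L|\leq1$, every point has a neighborhood which is a graph of bounded slope over a ball of fixed radius. The graph functions are bounded in $W^{3,2k}$, so they subconverge in $C^2$. At bounded distance from $p_j$, every limit is totally umbilic, and hence has parallel mean curvature by the Codazzi equation. It follows that $\Lo\to0$ and $|H|^2\to1/k$ uniformly on each intrinsic ball of fixed radius about $p_j$. By the Gauss equation, the sectional curvatures tend to $1/k$ on these balls. The Bonnet--Myers argument shows that one such ball is all of $\Sigma_j$ for large $j$. Bishop's inequality then bounds $\Vol\Sigma_j$, a contradiction.
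\end{proof}

\begin{proposition}\label{smooth}
Let $\mE$ be coercive. Let $\Phi_j:\Sigma_j\to\bR^n$ satisfy $\Vol\Sigma_j=1$, $\mE(\Phi_j)\leq\Lambda$, $\mE(\Phi_j)-\mE([\Phi_j])\to0$ and
\begin{equation}\label{noconc}
\lim_{r\to0}\limsup_{j\to\infty}\sup_y\km_{\Phi_j}(\bB_r(y))=0 .
\end{equation}
Then a subsequence lies in a single class, and this class contains a smooth minimizer.
\end{proposition}

\begin{proof}
\emph{Step 1: the flow.} Under a normal variation $\partial_t\Phi=V$ we have $\partial_tg=-2L\cdot V$ and
\[
\nabla_t\nabla^lL=\nabla^{l+2}V+\sum_{i_1+i_2+i_3=l}\nabla^{i_1}L*\nabla^{i_2}L*\nabla^{i_3}V,
\]
where $*$ denotes linear combinations of contractions; compare \cite[Section 2]{KS}. Hence the $L^2$ gradient of $\mE$ is
\[
\mG=2ak(-1)^{m+1}\Delta^mH+\mG',
\]
where $\mG'$ is a curvature polynomial of weight $k+1$ whose terms have at least three factors. For normal graphs over the initial immersion, $\partial_t\Phi=-\mG$ is a quasilinear parabolic system with scalar principal symbol $2a|\xi|_g^{k+2}$. So it has a smooth solution for a short time. As for the Willmore flow \cite{KS}, the solution extends past any finite time up to which all $\|\nabla^lL\|_\infty$ remain bounded.

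Run the flow from $\Phi_j$. It stays in $[\Phi_j]$, so over its whole interval of existence
\begin{equation}\label{dissipation}
\int\|\mG\|_2^2\,dt\leq\mE(\Phi_j)-\mE([\Phi_j])=o(1).
\end{equation}
Put $M=\|L\|_\infty$ and $Y_l=\|\nabla^lL\|_2^2$. Modulo integrals of terms with at least four factors, the reductions in Lemma \ref{normal} give $\|\mG\|_2^2=4a^2Y_k$ and $Y_l'=-4aY_{l+m+1}$. The omitted terms have weights $2k+2$ and $2l+k+4$, respectively. Estimate them by Lemma \ref{normal} and \eqref{interp}, and use that $\int|L|^k\leq C\Lambda$ along the flow. We get
\begin{align}
Y_k&\leq C_1\big(\|\mG\|_2^2+M^{k+2}\big),\label{elliptic}\\
Y_l'+2aY_{l+m+1}&\leq C(l)\,M^{2l+4},\label{parabolic}
\end{align}
with constants depending only on $\mE$, $\Lambda$ and $l$.

\emph{Step 2: concentration does not develop.} Take $\delta$ from Lemma \ref{sup} for $\eta=1/(2C_1)$. By \eqref{noconc}, fix $r\leq1$ with $\km_{\Phi_j}(\bB_{2r}(y))\leq\delta/2$ for all $y$ and all large $j$. For $\tau\in(0,1]$ to be chosen, let $t_j$ be the supremum of the times $t\leq\tau$ such that on $[0,t]$ the flow exists and satisfies
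\begin{equation}\label{bootstrap}
\tfrac12\leq\Vol\leq2,\qquad \sup_y\km(\bB_r(y))\leq\delta .
\end{equation}
On $[0,t_j)$, Lemma \ref{sup}, \eqref{elliptic} and \eqref{interp} give
\begin{equation}\label{control}
M^{k+2}\leq C(1+Y_k),\qquad Y_k+\int\rho_k\leq C\big(1+\|\mG\|_2^2\big),
\end{equation}
with $C$ independent of $j$ and $\tau$.

Let $\phi(X)=\zeta(|X-y|/r)$. After two integrations by parts, $\frac d{dt}\int\phi\,d\km=\int\mG\cdot W$. Here $|W|$ is bounded by a sum of monomials of weight at most $k+1$ in $|L|$, $|\nabla L|$ and $|\nabla^2L|$, so that $|W|^2\leq C(1+\rho_k)$. The volume is treated in the same way. Thus
\[
\Big|\frac d{dt}\int\phi\,d\km\Big|+\Big|\frac d{dt}\Vol\Big|\leq C\big(1+\|\mG\|_2^2\big).
\]
By \eqref{dissipation}, both quantities change by at most $C\tau+o(1)$ on $[0,t_j)$. Fix $\tau$ so that this is less than $\min\{\delta,1\}/4$ for large $j$. Then \eqref{bootstrap} holds on $[0,t_j)$ with a fixed margin.

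\emph{Step 3: smooth bounds.} By \eqref{parabolic}, \eqref{control} and \eqref{dissipation}, we have $Y_k'\leq C(1+Y_k)^2$ and $\int_0^{t_j}(1+Y_k)\,dt\leq C$. Therefore
\begin{equation}\label{gronwall}
1+Y_k(t)\leq C\big(1+Y_k(s)\big),\qquad 0\leq s\leq t<t_j .
\end{equation}
Note that bounds on $M$, on the volume and on infinitely many $Y_l$ imply bounds on every $\|\nabla^iL\|_\infty$. Indeed, \eqref{Ham} bounds each $\nabla^iL$ in each $L^q$ with $q<\infty$, and Morrey's inequality applies to $|\nabla^iL|$ in local graph coordinates.

Take $s=0$ in \eqref{gronwall}. For fixed $j$, it follows that $M$ is bounded on $[0,t_j)$, and by \eqref{parabolic} so is every $Y_l$. So the flow extends past $t_j$, and Step 2 forces $t_j=\tau$.

Next, average \eqref{gronwall} over $s\in(0,\tau/2)$. This bounds $Y_k$ and $M$ on $[\tau/2,\tau]$ independently of $j$. Suppose that $Y_l$ is bounded independently of $j$ on $[t',\tau]$, where $\tau/2\leq t'<\tau$. Then \eqref{parabolic} bounds $\int_{t'}^\tau Y_{l+m+1}\,dt$, and it also bounds $Y_{l+m+1}'$ from above. So $Y_{l+m+1}$ is bounded on $[t'',\tau]$ for each $t''>t'$. By induction, every $\|\nabla^iL\|_\infty$ is bounded at time $\tau$, independently of $j$.

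By Theorem \ref{compact}, after translation and reparametrization, a subsequence of the immersions at time $\tau$ converges smoothly to an immersion $\Psi$. For large $j$ we have $[\Phi_j]=[\Psi]$, and $\mE(\Psi)\leq\lim\mE(\Phi_j)=\mE([\Psi])$.
\end{proof}

\section{Proof of Main Results}\label{conclusion}

The algebraic lemmas of \cite{BK,WY} use the full orthogonal groups. To stay in a given class we need a connected group.

\begin{lemma}\label{algebra}
Let $P_1,P_2$ be nonzero tracefree symmetric bilinear forms on $\bR^k$ with values in $\bR^{n-k}$. Then $Q\mapsto\langle P_1,Q\cdot P_2\rangle$ takes both signs on $SO(k)\times SO(n-k)$.
\end{lemma}

\begin{proof}
As $k\geq3$, the space $V$ of scalar tracefree symmetric forms is a nontrivial absolutely irreducible representation of $SO(k)$. So the function has mean zero, and it suffices to show that it does not vanish identically. Suppose it does. By Burnside's theorem the elements of $SO(k)$ span $\operatorname{End}V$, so $\langle P_1,(E\otimes T)P_2\rangle=0$ for all $E\in\operatorname{End}V$ and $T\in SO(n-k)$. A suitable $E$ of rank one gives nonzero $\xi_1,\xi_2\in\bR^{n-k}$ with $\xi_1\cdot T\xi_2=0$ for all $T$. This is impossible.
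\end{proof}

\begin{proof}[Proof of Theorem \ref{Main1}]
Choose non-umbilic points $p_i\in\Sigma_i$. By Lemma \ref{classes}, the given connected sum is obtained from M\"obius images of $(\Phi_i,p_i)$ with $P_1,P_2$ tracefree. These forms are nonzero, because umbilicity is M\"obius invariant. By Lemma \ref{algebra}, we can rotate the second immersion by an element of $SO(k)\times SO(n-k)$ so that $a\langle P_1,P_2\rangle>0$. This does not change $[\Phi_\ep]$. Proposition \ref{asymptotics} now gives $e(\Phi_\ep)<e(\Phi_1)+e(\Phi_2)$ for small $\ep$. A rotation of $\bS^n$ moves the image of $\Phi_\ep$ into $\bR^n$.
\end{proof}

From now on $\mE$ is coercive, so $\mE\geq\mE_0>0$ by Lemma \ref{weak}. Let $\mA_0$ be the set of admissible classes. For $\kappa>0$, let $\mA_\kappa$ be the set of all classes $\sigma$ with
\begin{equation}\label{Akappa}
(1+\kappa)\mE(\sigma)+\mE_0\leq\gamma_{\chi(\sigma)+2},
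\end{equation}
where $\chi(\sigma)$ is the Euler characteristic of the domain.

\begin{proposition}\label{induction}
Fix $\kappa\geq0$. For every $\Lambda$, only finitely many $\sigma\in\mA_\kappa$ have $e(\sigma)\leq\Lambda$, and each of them contains a smooth minimizer.
\end{proposition}

\begin{proof}
The assertion is vacuous for $\Lambda<0$. Suppose that the supremum $\Lambda_*$ of the values for which it holds is finite. Then there are $\sigma_j\in\mA_\kappa$ with $e(\sigma_j)\leq\Lambda_*+o(1)$ which are either pairwise distinct or all without minimizers. Choose $\Phi_j\in\sigma_j$, with image in $\bR^n$, such that $e(\Phi_j)=e(\sigma_j)+o(1)$. Write $\km_j=\km_{\Phi_j}$. It suffices to verify the hypotheses of Proposition \ref{smooth}, since its conclusion contradicts the choice of $\sigma_j$. We pass to subsequences freely. By \eqref{rhobound}, $\int\rho$ is uniformly bounded for all M\"obius images of the $\Phi_j$ in $\bR^n$.

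\emph{Step 1: normalization.} If the mass of $\km_j$ tends to zero, dilate to unit volume and we are done. So assume that the mass has a positive limit. After a translation and dilation, $\overline{\bB}_1(0)$ is a smallest closed ball carrying at least half of $\km_j$. Then the weak limit of $\km_j$ on $\bS^n$ is not concentrated at $\infty$. Nor is it concentrated at one finite point, since balls of radius $\frac12$ carry less than half of the mass. By Lemma \ref{mono}(ii), we may assume that all the images miss one fixed ball. Apply a fixed orientation preserving M\"obius transformation sending its center to $\infty$. Now the images lie in a fixed ball, the volumes are bounded by Lemma \ref{mono}(i), and $\km_j$ converges weakly to a nonzero measure $\km$ which is not concentrated at one point.

If $\km$ has no atoms, then \eqref{noconc} holds. It still holds after dilating to unit volume, because the dilation factors are bounded below, and again we are done. It remains to exclude an atom, which we may place at $0$.

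\emph{Step 2: splitting.} There are $c>0$ and $s_j\to0$ such that $\bB_{s_j}(0)$ and the complement of $\bB_{\sqrt{s_j}}(0)$ both have $\km_j$-measure at least $c$. Apply Lemma \ref{slice} with $t_j=\sqrt{s_j}$. For large $j$, every component of $Z_j$ separates $\Sigma_j$. If $\kappa=0$, this holds by admissibility. If $\kappa>0$, nonseparating components would give $\gamma_{\chi(\sigma_j)+2}\leq\mE(\sigma_j)+\mE_0+o(1)$ by Proposition \ref{cut}(ii), contrary to \eqref{Akappa}.

So the components of $\Sigma_j\setminus Z_j$ are the vertices of a tree of bounded size, whose edges are the components of $Z_j$. On some component inside $\bB_{r_j}(0)$, and on some component outside it, $\int|\Lo|^k$ is bounded away from zero. Let $S_j$ be an edge on the path between these two, and cut along it by Proposition \ref{cut}(i). By Lemma \ref{weak}(iii), there is $c_1>0$ with
\begin{equation}\label{split}
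e(\Phi_j^-)+e(\Phi_j^+)=e(\sigma_j)+o(1),\qquad e(\Phi_j^\pm)\geq c_1 .
\end{equation}

\emph{Step 3: the classes $[\Phi_j^\pm]$ lie in $\mA_\kappa$ for large $j$.} Let $\kappa=0$. A nonseparating sphere in a summand could be moved off the added disc, and it would then be nonseparating in $\Sigma_j$. So the summands are admissible. Let $\kappa>0$, and let $\chi^\pm$ be the Euler characteristics of the summands, so that $\chi^-+\chi^+=\chi(\sigma_j)+2$. Lemma \ref{weak}(i) gives $\gamma_{\chi(\sigma_j)+2}\leq\gamma_{\chi^\pm+2}+e(\Phi_j^\mp)$. By \eqref{Akappa} and \eqref{split},
\[
\gamma_{\chi^\pm+2}\geq(1+\kappa)\mE(\Phi_j^\pm)+\mE_0+\kappa\,e(\Phi_j^\mp)+o(1),
\]
and the claim follows from $e(\Phi_j^\mp)\geq c_1$.

\emph{Step 4: the contradiction.} By \eqref{split}, $e(\Phi_j^\pm)\leq\Lambda_*-c_1/2$ for large $j$. By the definition of $\Lambda_*$, we may assume that $[\Phi_j^\pm]$ is independent of $j$ and contains a minimizer $\Psi^\pm$. By Lemma \ref{classes}, we may also assume that $\sigma_j=\sigma$ is a fixed connected sum of $[\Psi^-]$ and $[\Psi^+]$. Then
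\[
e(\sigma)\leq e(\Psi^-)+e(\Psi^+)\leq e(\Phi_j^-)+e(\Phi_j^+)=e(\sigma)+o(1).
\]
Hence $e(\sigma)=e(\Psi^-)+e(\Psi^+)$ and $e(\Psi^\pm)=\lim e(\Phi_j^\pm)\geq c_1$. So neither $\Psi^-$ nor $\Psi^+$ is a round sphere. Theorem \ref{Main1} gives $e(\sigma)<e(\Psi^-)+e(\Psi^+)$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Main2}]
Parts (i) and (ii) are Proposition \ref{induction} with $\kappa=0$. For (iii), apply Theorem \ref{Main1} to minimizers in $\sigma_1$ and $\sigma_2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Main3}]
Suppose $\gamma_\chi+\mE_0<\gamma_{\chi+2}$. For small $\kappa>0$, all classes with Euler characteristic $\chi$ and $\mE(\sigma)\leq\gamma_\chi+\kappa$ satisfy \eqref{Akappa}. By Proposition \ref{induction} they are finite in number and contain minimizers. So $\gamma_\chi$ is attained.

For the second claim we use the averaging argument of Chern and Lashof \cite{CL}. Almost every height function on $\Sigma$ is a Morse function, and it has at least $\sum_{0<i<k}b_i(\Sigma)\geq\chi(\Sigma)-2$ critical points of index other than $0$ and $k$. These correspond to unit normals $\xi$ for which $L\cdot\xi$ is indefinite. The eigenvalues of such a form are bounded in absolute value by $2|\Lo|$, so $|\det(L\cdot\xi)|\leq C|\Lo|^k$. The area formula for the Gauss map of the unit normal bundle gives
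\[
\chi(\Sigma)-2\leq C_0\int_\Sigma|\Lo|^k,\qquad C_0=C_0(k,n).
\]
Now let $\gamma_\chi$ refer to $\mE+\mu\int|\Lo|^k$ with $2\mu>C_0\mE_0$, and put $J_i=\gamma_{2i}-i\mE_0$ for $i\geq1$. Then
\[
J_i\geq\Big(\frac{2\mu}{C_0}-\mE_0\Big)i-\frac{2\mu}{C_0},
\]
so $J_i$ grows at least linearly. On the other hand, taking connected sums with a fixed embedded $\bS^2\times\bS^{k-2}$ shows, by Lemma \ref{weak}(i), that each $J_i$ is finite and that $J_{i+1}-J_i$ is bounded above. Hence $J_{i+1}>J_i$ for a set of $i$ of positive lower density. For these $i$ we have $\gamma_{2i}+\mE_0<\gamma_{2i+2}$.
\end{proof}

\end{document}
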